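\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,eucal,times}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{conv}[equation]{Conventions}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{exam}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\fs}{\mathsf{s}}
\newcommand{\ft}{\mathsf{t}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ad}{\mathsf{ad}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\Fr}{\mathsf{Fr}}
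\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\degg}{\mathsf{deg}}

\begin{document}

\title{Wild Automorphisms of the Second Weyl Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\textbf{MSC Numbers (2020)}: Primary 16S32, 16W20; Secondary 14R10, 16W25, 17B63. \newline
\textbf{Keywords}: Weyl algebras, locally nilpotent derivations, tame automorphisms, symplectomorphisms}

\begin{abstract}
Every automorphism of the first Weyl algebra is tame, by a theorem of Dixmier. This paper shows that the second Weyl algebra $\A_2$ has wild automorphisms over every field of characteristic $0$. An example is the exponential of the inner derivation by $(x_1y_2+x_2^2)^2$. The same holds for polynomial symplectomorphisms of affine $4$-space. We also determine all the tame automorphisms of $\A_2$ that fix $x_1$, and we present the tame group as an amalgamated product of two subgroups with one additional relation.
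\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the group of automorphisms that can be assembled from the simplest locally nilpotent derivations of a Weyl algebra.

\begin{defn}
Let $\FF$ be a field of characteristic $0$. The Weyl algebra $\A_n$ has generators $x_1,\dots,x_n,y_1,\dots,y_n$ and relations $[y_i,x_j]=\delta_{ij}$, $[x_i,x_j]=[y_i,y_j]=0$. The Poisson algebra $\PP_n$ is the polynomial algebra on these generators, with the same values for the bracket $\{\,,\}$. For $g\in\FF[x_1,\dots,x_n]$, the \emph{transvection} $\phi_g=\exp(-\ad_g)$ of either algebra is given by
$$\phi_g(x_i)=x_i,\qquad \phi_g(y_i)=y_i+\partial g/\partial x_i.$$
An automorphism is \emph{tame} if it is a product of transvections and linear automorphisms from $\Sp_{2n}(\FF)$. Otherwise it is \emph{wild}.
\end{defn}

Dixmier \cite{Dix} proved in 1968 that $\A_1$ has no wild automorphisms. For $\PP_1$ this follows from the theorem of Jung and van der Kulk \cite{Jung,vdK}. Benkart, Lopes, and Ondrus found a similar picture for the Ore extensions $\A_h\subseteq\A_1$ with relation $[\hat y,x]=h(x)$. When $h\notin\FF$, their automorphisms are built from affine substitutions and from the maps $\hat y\mapsto\hat y+g(x)$, which are exponentials of locally nilpotent derivations (see \cite{BLO1}, \cite[Sec.~4.2]{BLO}, and the recent paper \cite{BLM}).

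For $n\geq 2$, it is a long-standing problem whether the corresponding exponentials and the linear maps account for all automorphisms. Belov-Kanel and Kontsevich \cite{BKK} showed that the tame groups of $\A_n$ and $\PP_n$ are canonically isomorphic, and left open whether either algebra has wild automorphisms. Tame automorphisms of $\PP_n$ approximate an arbitrary one to any finite order \cite{KGE}, so no finite jet can detect wildness. The recent counterexamples to the higher Dixmier and Poisson conjectures (see for example \cite{Long}) concern non-invertible endomorphisms and do not address this question.

Wild automorphisms are known for some other algebras. Joseph \cite{Jos} found one for the enveloping algebra of $\mathfrak{sl}_2$, and Alev \cite{Alev} for that of the Heisenberg algebra. Shestakov and Umirbaev \cite{SU1,SU2} proved that Nagata's automorphism \cite{Nag} of the polynomial algebra in three variables is wild, and Lamy and V\'en\'ereau \cite{LV} treated the affine quadric threefold. All these algebras have Gelfand--Kirillov dimension $3$. To our knowledge, no automorphism of any $\A_n$ or $\PP_n$ has been proved to be wild. Our main result settles the case $n=2$.

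\begin{thm}\label{T:wild}
Let $\B$ be $\A_2$ or $\PP_2$. For $h\in\FF[x_1]$, set $\Delta_h=hy_2+x_2^2$, and let $f\in\FF[t]$ have degree at least $2$. Then the automorphism
$$\nu_{h,f}=\exp\big(\ad_{f(\Delta_h)}\big)$$
of $\B$ is wild if and only if $h\notin\FF$. In particular, $\A_2$ and $\PP_2$ have wild automorphisms.
\end{thm}

The automorphisms $\nu_{h,f}$ follow the pattern of the examples of Nagata and Joseph; what is new is their wildness. It does not follow from \cite{SU2}, because Nagata's automorphism is tame as a polynomial automorphism in four variables \cite{Smith}.

We obtain the structure of the tame group $\TT$ of $\B$ as well. Let $\fs$ be the automorphism that fixes $x_1,y_1$ and sends $x_2\mapsto y_2$, $y_2\mapsto -x_2$. Let $\ft$ be the automorphism that interchanges the indices $1$ and $2$. Write $\TT_0$ for the group generated by $\fs$ and the transvections, and $\TT_1$, $\TT_2$ for the stabilizers in $\TT$ of the subalgebras $\FF[x_1]$, $\FF[x_1,x_2]$.

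\begin{thm}\label{T:tame}
Let $\B$ be $\A_2$ or $\PP_2$.
\begin{itemize}
\item[{\rm (a)}] An automorphism of $\B$ that fixes $x_1$ is tame if and only if it belongs to $\TT_0$.
\item[{\rm (b)}] $\TT$ is the quotient of the amalgamated product $\TT_1*_{\TT_1\cap\TT_2}\TT_2$ by the single relation stating that $\fs$ commutes with $\ft\fs\ft$.
\end{itemize}
\end{thm}

Part (b) is a counterpart of the results of Umirbaev \cite{Um} and Wright \cite{Wr} on tame automorphisms in three variables.

The proofs are carried out in $\PP_2$. We consider the images $\FF[x,u]$ of $\FF[x_1,x_2]$ under automorphisms, and measure such a subalgebra by the degree of the $2$-form $dx\wedge du$, in place of the degrees of its generators. When an elementary move lowers this height, the symplectic form forces a partial derivative on $\FF[x,u]$ to lower degrees (Lemmas \ref{L:height} and \ref{L:der}). In Section \ref{S:lower}, we use this to compare two moves that lower the height. Either they fit into squares (Proposition \ref{P:square}), or one of them leads to a local minimum of a special kind, from which that move can be recovered (Proposition \ref{P:exc}). Section \ref{S:P2} turns these local statements into Theorem \ref{T:sink} and derives the results for $\PP_2$. Section \ref{S:A2} transfers them to $\A_2$ by restricting automorphisms to the center in prime characteristic.

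Several ideas come from earlier work. Degrees of $2$-forms, and the derivative estimate in Proposition \ref{P:exc}\,(a), go back to \cite{SU1}. Degrees with values in $\ZZ^n$ were used for such problems by Kuroda \cite{Kur}. The use of a simply connected complex is modeled on \cite{BFL,Lamy}. The reduction modulo $p$ is that of Tsuchimoto \cite{Ts} and of \cite{BKK}. We do not use the Shestakov--Umirbaev theorem itself, and we do not settle the case $n\geq3$ (see Remark \ref{R:stable}).

\section{Preliminaries}

We begin with two facts that hold in both $\A_2$ and $\PP_2$. The derivation $\ad_{\Delta_h}$ acts by
$$x_1\mapsto0,\qquad x_2\mapsto h,\qquad y_2\mapsto-2x_2,\qquad y_1\mapsto-h'y_2,$$
so it is locally nilpotent. Since $\ad_{f(\Delta_h)}$ is the product of $\ad_{\Delta_h}$ with an operator that commutes with it, $\ad_{f(\Delta_h)}$ is locally nilpotent too. Thus $\nu=\nu_{h,f}$ is an automorphism, and
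\begin{equation}\label{eq:nu}
\nu(x_1)=x_1,\qquad \nu(\Delta_h)=\Delta_h,\qquad \nu(x_2)=x_2+hf'(\Delta_h).
\end{equation}

\begin{lemma}\label{L:stab}
Let $\varphi$ be an automorphism of $\A_2$ or $\PP_2$ that maps $\FF[x_1,x_2]$ onto itself.
\begin{itemize}
\item[{\rm (a)}] If $\varphi(x_1)=x_1$, then $\varphi$ is a product of a transvection, a map $\exp(\ad_{y_2Q(x_1)})$, and a diagonal element of $\Sp_4(\FF)$ that fixes $x_1$. In particular, $\varphi\in\TT_0$.
\item[{\rm (b)}] In general, $\varphi$ is a product of maps as in {\rm (a)} and copies of $\ft$. In particular, $\varphi$ is tame.
\end{itemize}
\end{lemma}

\begin{proof}
The centralizer of $x_1,x_2$ is $\FF[x_1,x_2]$. Hence an automorphism fixing $x_1,x_2$ sends $y_i$ to $y_i+g_i(x_1,x_2)$, with $g_1dx_1+g_2dx_2$ closed, and is a transvection. In (a) we have $\varphi(x_2)=\lambda x_2+Q(x_1)$, which gives the factorization. The second factor is the conjugate of a transvection by $\fs$. The third lies in the copy of $\mathsf{SL}_2(\FF)$ generated by $\fs$ and the maps $\phi_{cx_2^2}$. Part (b) follows, since by \cite{Jung,vdK} the automorphisms $x_2\mapsto\lambda x_2+Q(x_1)$ and $x_1\leftrightarrow x_2$ generate the automorphism group of $\FF[x_1,x_2]$.
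\end{proof}

The quadratic transvections and their conjugates by $\fs\ft\fs\ft$ generate $\Sp_4(\FF)$. Therefore $\TT$ is generated by $\fs$, $\ft$, and the transvections. From here until the end of Section \ref{S:P2}, we work in $\PP_2$.

\begin{conv}\quad
\begin{itemize}
\item We write $(z_1,z_2,z_3,z_4)=(x_1,x_2,y_2,y_1)$. The \emph{weight} of $a\in\ZZ^4$ is $\wt(a)=a_1+2a_2+3a_3+4a_4$. The group $\ZZ^4$ is ordered by weight, with ties broken lexicographically. Then $\ZZ_{\geq0}^4$ is well ordered.
\item The \emph{degree} $|f|\in\ZZ^4$ of a polynomial is the largest exponent occurring in it. We set $|0|=-\infty$ and $|f/g|=|f|-|g|$. Thus a polynomial of negative degree is $0$, and polynomials of equal degree have proportional leading terms.
\item Differential forms are expressed in the basis of wedge products of the $dz_i/z_i$. The degree of a form is the largest degree of a coefficient. Then $|df|=|f|$ when $|f|\neq0$. Also $|\xi\wedge\eta|\leq|\xi|+|\eta|$, with equality when the leading terms have nonzero product.
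\item $\omega=dy_1\wedge dx_1+dy_2\wedge dx_2$. Both summands have degrees of weight $5$.
\end{itemize}
\end{conv}

\subsection{Frames and polarizations}\hfil\smallskip

A \emph{frame} is the image $(x,y;u,v)$ of $(x_1,y_1;x_2,y_2)$ under a Poisson automorphism, tame or not. Every frame satisfies
\begin{equation}\label{eq:omega}
dy\wedge dx+dv\wedge du=\omega.
\end{equation}
Subscripts $x,y,u,v$ on polynomials denote partial derivatives with respect to the frame at hand. If $(x,y;u,v)$ is a frame, $g\in\FF[x,u]$, and $Q\in\FF[x]$, then the following are frames too:
\begin{gather*}
(u,v;x,y),\qquad (x,y;v,-u),\\
(x,\,y+g_x;\,u,\,v+g_u),\qquad (x,\,y-Q'v;\,u+Q,\,v).
\end{gather*}

\begin{defn}
A \emph{polarization} is a subalgebra $\LL=\FF[x,u]$, where $(x,y;u,v)$ is a frame. Its \emph{height} is $e(\LL)=|dx\wedge du|$, which does not depend on the generators. For each frame, the polarizations $\FF[x,u]$ and $\FF[x,v]$ are called \emph{neighbors with pivot} $x$. A \emph{lower neighbor} of $\LL$ is a neighbor of strictly smaller height, and $\LL$ is a \emph{sink} if it has none.
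\end{defn}

Two neighbors with pivot $x$ intersect in $\FF[x]$. So they determine the pivot up to a substitution $x\mapsto\lambda x+\mu$, and we do not distinguish between pivots related in this way.

\begin{lemma}\label{L:nbrs}
Let $(x,y;u,v)$ be a frame and $\LL=\FF[x,u]$.
\begin{itemize}
\item[{\rm (a)}] The neighbors of $\LL$ with pivot $x$ are the algebras $\FF[x,v+G]$ with $G\in\LL$. At most one of them is lower than $\LL$.
\item[{\rm (b)}] The neighbors of $\LL$ with pivot $z=u+Q(x)$ are the algebras $\FF[z,\,y-Q'v+G]$ with $G\in\LL$.
\end{itemize}
\end{lemma}

\begin{proof}
Each $\FF[x,v+G]$ is a neighbor, because $G=g_u$ for some $g\in\LL$. Conversely, suppose $(x,\tilde y;\tilde u,\tilde v)$ is a frame with $\FF[x,\tilde u]=\LL$. Then $\tilde u\in\lambda u+\FF[x]$ with $\lambda\in\FF^*$. So $\lambda\tilde v-v$ Poisson commutes with $x$ and $u$, and lies in $\LL$. If $\FF[x,v+G]$ and $\FF[x,v+H]$ are both lower than $\LL$, then $|(G-H)_u\,dx\wedge du|<|dx\wedge du|$. Hence $G-H\in\FF[x]$, and the two algebras coincide. For (b), apply (a) to the frame $(z,v;x,y-Q'v)$.
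\end{proof}

The next lemma is where the symplectic form first constrains the heights.

\begin{lemma}\label{L:height}
Let $\LL$ and $\LL'$ be neighbors with pivot $x$, and assume $e(\LL')\leq e(\LL)$.
\begin{itemize}
\item[{\rm (a)}] $e(\LL)+e(\LL')>2|x|$ and $2(e(\LL)-|x|)>|\omega|$. In particular, $e(\LL)>|x|$.
\item[{\rm (b)}] If $e(\LL')=e(\LL)$, then $\LL$ and $\LL'$ have a common lower neighbor with pivot $x$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\LL=\FF[x,u]$ and $\LL'=\FF[x,v]$ for a frame $(x,y;u,v)$. Choose $E=z_i\,\partial/\partial z_i$ with $|E(x)|=|x|$, and set
$$\xi=du-\frac{E(u)}{E(x)}\,dx,\qquad \eta=dv-\frac{E(v)}{E(x)}\,dx.$$
Then $dx\wedge\xi=dx\wedge du$, and $E(x)\xi$ is the contraction of $dx\wedge du$ with $E$. Therefore $|\xi|=e(\LL)-|x|$, and likewise $|\eta|=e(\LL')-|x|$. By \eqref{eq:omega},
$$dx\wedge\eta\wedge\xi=dx\wedge\omega.$$
The coefficients of $dx\wedge\omega$ are the four elements $z_j\,\partial x/\partial z_j$, each multiplied by $\pm x_1y_1$ or $\pm x_2y_2$. So the degree of this form has weight $\wt|x|+5$. It follows that $\wt(|\xi|+|\eta|)\geq5$. As $|\xi|\geq|\eta|$ and weights are integers, $\wt(2|\xi|)\geq6$. This proves (a).

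Suppose $|\xi|=|\eta|$. Then $\wt(|\xi|+|\eta|)\geq6$, so the leading terms of $dx$, $\eta$, $\xi$ have product $0$. Each of these leading terms is a monomial times a vector in $\FF^4$. The $i$th entry of the vector is nonzero for $dx$, and is zero for $\xi$ and $\eta$. Hence $|\eta-c\xi|<|\xi|$ for some $c\in\FF^*$, and $\FF[x,v-cu]$ is the required neighbor.
\end{proof}

\subsection{The derivations $D_x$ and $D_u$}\hfil\smallskip

We now extend the partial derivatives of a polarization to derivations whose effect on degrees is controlled by the height. Adjoin to $\FF(z_1,\dots,z_4)$ eight indeterminates $c_{ai}$, for $a=1,2$ and $1\leq i\leq4$, regarded as constants of degree $0$. Call the resulting field $\KK$. The derivations $\theta_a=\sum_ic_{ai}z_i\,\partial/\partial z_i$ of $\KK$ commute. They satisfy $|\theta_af|\leq|f|$, with equality unless $|f|=0$.

The six $2\times2$ minors of $(c_{ai})$ are linearly independent over $\FF$. Consequently, evaluating a $2$-form with coefficients in $\FF(z_1,\dots,z_4)$ at $(\theta_1,\theta_2)$ preserves its degree. Given a frame $(x,y;u,v)$, define for $f,g\in\KK$
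$$\langle f,g\rangle=\frac{\theta_1f\,\theta_2g-\theta_2f\,\theta_1g}{\theta_1x\,\theta_2u-\theta_2x\,\theta_1u},\qquad D_xf=\langle f,u\rangle,\qquad D_uf=\langle x,f\rangle .$$

\begin{lemma}\label{L:der}
Let $\LL=\FF[x,u]$, $e=e(\LL)$, and $\theta=\theta_1$.
\begin{itemize}
\item[{\rm (a)}] $D_x$ and $D_u$ are commuting derivations of $\KK$ that restrict to $\partial/\partial x$ and $\partial/\partial u$ on $\LL$. Moreover,
$$\theta f=D_xf\,\theta x+D_uf\,\theta u,\qquad \langle f,g\rangle=D_xf\,D_ug-D_uf\,D_xg.$$
\item[{\rm (b)}] $|D_xf|\leq|f|+|u|-e$ and $|D_uf|\leq|f|+|x|-e$.
\item[{\rm (c)}] Any polarization $\FF[f,g]$ has height $e+|\langle f,g\rangle|$.
\item[{\rm (d)}] The element $\varepsilon=D_xv-D_uy$ has degree $|\omega|-e$.
\end{itemize}
\end{lemma}

\begin{proof}
The derivations $D_x,D_u$ form the basis of $\KK\theta_1+\KK\theta_2$ dual to $dx,du$. This space is closed under commutators, and $[D_x,D_u]$ kills $x$ and $u$. That gives (a). The denominator of $\langle f,g\rangle$ has degree $e$, which gives (b) and (c). For (d), evaluate \eqref{eq:omega} at $(\theta_1,\theta_2)$ and divide by that denominator.
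\end{proof}

\section{The Lower Neighbors of a Polarization}\label{S:lower}

The main results of this section are Propositions \ref{P:exc} and \ref{P:square}. The first describes a class of exceptional lower neighbors. The second shows that any two of the remaining lower neighbors are joined through polarizations of smaller height.

\subsection{Elements of small degree}\hfil

\begin{lemma}\label{L:small}
Let $\LL=\FF[x,u]$ be a polarization. Assume that $\delta=e(\LL)-|u|$ is positive and that $|x|\notin\ZZ|u|$. Let $G\in\LL$.
\begin{itemize}
\item[{\rm (a)}] If $G$ has degree $m\geq1$ as a polynomial in $x$, then $|G|\geq|x|+(m-1)\delta$.
\item[{\rm (b)}] If $|x|<|u|$ and $|G|\leq|u|$, then $G=cu+Q(x)$ with $c\in\FF$ and $|Q|\leq|u|$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{L:der}\,(b), $D_x$ lowers degrees by at least $\delta$. In (a), we have $D_x^{m-1}G=a(u)x+b(u)$ with $a\neq0$. The two summands have different degrees, so this element has degree at least $|x|$.

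For (b), use induction on $m$, the case $G\in\FF[u]$ being clear. Since $|G_x|<|u|$, we may write $G_x=cu+Q'(x)$ with $|Q'|\leq|u|$. Then $G=G_1+P(u)$, where $G_1=cxu+Q(x)$ has degree at most $|x|+|u|<2|u|$. Hence $\degg\,P\leq1$ and $|G_1|\leq|u|$. Suppose $c\neq0$. Then $cu$ and $Q'$ have opposite leading terms, because $|G_x|<|u|$. As $\degg\,Q\geq2$, the leading terms of $cxu$ and $Q$ cannot also be opposite. So $|G_1|=|x|+|u|$, a contradiction. Thus $c=0$, and $G$ has the stated form.
\end{proof}

\subsection{Basic estimates}\hfil\smallskip

Call a frame $(x,y;u,v)$ \emph{descending} if $|x|<|u|$ and $\FF[u,y]$ is lower than $\LL=\FF[x,u]$. For such a frame, we use the notation
\begin{gather*}
e=e(\LL),\qquad \delta=e-|u|,\qquad \gamma=|u|-|x|,\\
\alpha=D_xy,\qquad \sigma=D_uy,\qquad \tau=D_uv,
\end{gather*}
so that $D_xv=\sigma+\varepsilon$. The symbol $o(a)$ stands for an element of $\KK$ of degree less than $a$.

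Lemma \ref{L:height}\,(a), applied to the pivot $u$, gives $2\delta>|\omega|$. Since $e\leq|x|+|u|$, we have $0<\delta\leq|x|$, and $|\omega|-e<\delta-|u|\leq-\gamma$. By Lemma \ref{L:der},
\begin{equation}\label{eq:basic}
|D_xf|\leq|f|-\delta,\qquad |D_uf|\leq|f|-\delta-\gamma,\qquad |\alpha|<0,\qquad |\varepsilon|<-\gamma.
\end{equation}
As the derivations commute, $D_x\sigma=D_u\alpha$ and $D_x\tau=D_u\sigma+D_u\varepsilon$. Therefore,
\begin{equation}\label{eq:tau}
D_x\tau=D_u\sigma+o(-2\gamma-\delta),
\end{equation}
and for all $j\geq1$,
\begin{equation}\label{eq:higher}
\begin{gathered}
|D_x^j\sigma|<-\gamma-j\delta,\qquad |D_x^{j+1}v|<-\gamma-j\delta,\\
|D_x^{j+1}\tau|<-2\gamma-(j+1)\delta.
\end{gathered}
\end{equation}
Finally, Lemma \ref{L:der}\,(a) gives
\begin{equation}\label{eq:euler}
\theta y=\alpha\,\theta x+\sigma\,\theta u,\quad\ \theta v=(\sigma+\varepsilon)\theta x+\tau\,\theta u,\quad\ \langle y,v\rangle=\alpha\tau-\sigma(\sigma+\varepsilon).
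\end{equation}
Because $|\alpha\,\theta x|<|u|$, the first of these identities shows that
\begin{equation}\label{eq:sigma}
|\sigma|<0\ \text{ if }\ |y|<|u|,\qquad\quad |\sigma|=|y|-|u|\ \text{ if }\ |y|>|u|.
\end{equation}

\subsection{Exceptional neighbors}\hfil

\begin{defn}\label{D:exc}
A lower neighbor $\MM$ of $\LL$ is \emph{exceptional} if there is a descending frame $(x,y;u,v)$ with $\LL=\FF[x,u]$, $\MM=\FF[u,y]$, and
$$|u|<|y|<2|u|-\delta,\qquad |v|\leq|y|.$$
The other lower neighbors of $\LL$ are \emph{ordinary}.
\end{defn}

We do not know whether exceptional neighbors exist. The next result makes it unnecessary to decide.

\begin{prop}\label{P:exc}
Let $\MM$ be an exceptional neighbor of $\LL$, with a frame as in Definition \ref{D:exc}.
\begin{itemize}
\item[{\rm (a)}] Every nonconstant element of $\MM$ has degree at least $|u|$.
\item[{\rm (b)}] $\MM$ is not an exceptional neighbor of any polarization other than $\LL$.
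\item[{\rm (c)}] $\MM$ is a sink.
\end{itemize}
\end{prop}

\begin{proof}
Put $e'=e(\MM)=e+|\alpha|$.

(a) Lemma \ref{L:height}\,(a) gives $|u|-e'<\delta$. So Lemma \ref{L:der}\,(b), applied to $\MM$, gives $|G_y|<|G|+\delta$ for $0\neq G\in\MM$. Let $G\in\MM$ be nonconstant. Let $d$ be the largest degree of a monomial $u^iy^j$ occurring in $G$, and let $G^+$ be the sum of the terms of that degree. Write $\bar u,\bar y$ for the leading terms of $u,y$. If $G^+(\bar u,\bar y)\neq0$, then $|G|=d\geq|u|$.

Otherwise, $G^+$ has at least two terms. Hence $p|y|=q|u|$ for coprime positive integers $p,q$. Here $q\geq3$, since $1<q/p<2$. Over the algebraic closure of $\FF$, the polynomial $G^+$ is a product of a monomial and factors $y^p-\lambda u^q$. Suppose $k\geq1$ of these factors vanish at $(\bar u,\bar y)$. Then $d\geq3k|u|$. Moreover, $\partial^kG^+/\partial y^k$ does not vanish at $(\bar u,\bar y)$, so $\partial^kG/\partial y^k$ has degree $d-k|y|$. It follows that
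$$|G|>d-k(|y|+\delta)>3k|u|-2k|u|\geq|u|.$$

(b) By (a), $u$ is a nonconstant element of $\MM$ of least degree. This determines it up to a substitution $u\mapsto\lambda u+\mu$. So if $\MM$ is an exceptional neighbor of $\tilde\LL$, then the pivot is $u$, and $\tilde\LL=\FF[\tilde x,u]$ with $|\tilde x|<|u|$. By Lemma \ref{L:nbrs}\,(a), $\tilde x=\lambda x+G$ with $\lambda\in\FF^*$ and $G\in\MM$. As $|G|<|u|$, part (a) shows that $G\in\FF$. Thus $\tilde\LL=\LL$.

(c) Suppose $\MM$ has a lower neighbor with pivot $z$. By (a) and Lemma \ref{L:height}\,(a),
$$|u|\leq|z|<e'<e<2|u|.$$
Hence Lemma \ref{L:small}\,(a) applies to $\MM=\FF[y,u]$. It shows that an element of degree at least $2$ in $y$ has degree at least $|y|+e'-|u|>e'$. So $z=a(u)y+b(u)$. The two summands have different degrees and $|z|<2|u|$, so we may assume that $z=u$ or $z=y+cu$ with $c\in\FF$.

If $z=u$, the neighbor is $\FF[u,x+G]$ with $G\in\MM$. By Lemma \ref{L:der}\,(c), the element $\langle x+G,u\rangle=1+G_y\alpha$ has degree less than $|\alpha|<0$. Therefore $|G_y|=e-e'$. This lies strictly between $0$ and $|u|$, contrary to (a).

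If $z=y+cu$, replace the frame by $(x,y+cu;u,v+cx)$, which still satisfies Definition \ref{D:exc}. Then $z=y$, so $e'>|y|$, and the neighbor is $\FF[y,v+G]$ with $G\in\MM$. By \eqref{eq:euler},
$$\langle y,v+G\rangle=\alpha\tau-\sigma(\sigma+\varepsilon)+\alpha G_u=o(|\alpha|).$$
Now $|\sigma|=|y|-|u|>0$ by \eqref{eq:sigma}. Also $|\tau|\leq|\sigma|$, by \eqref{eq:euler} and the assumption $|v|\leq|y|$. Consequently $|G_u|=2|\sigma|-|\alpha|$, and
$$0<|G_u|=2|\sigma|+e-e'<2|\sigma|+e-|y|=|y|-|u|+\delta<|u|.$$
This again contradicts (a).
\end{proof}

\subsection{Main result on lower neighbors}\hfil

\begin{prop}\label{P:square}
Suppose $\LL$ has distinct lower neighbors $\MM$ and $\MM'$, with pivots $u$ and $z$ respectively. Assume that $|z|\leq|u|$ and that $\MM$ is ordinary. Then there is a frame $(x,y;u,v)$ such that
\begin{itemize}
\item[{\rm (i)}] $\LL=\FF[x,u]$ and $\MM=\FF[u,y]$;
\item[{\rm (ii)}] $x$ has the least degree among the nonconstant elements of $\LL$;
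\item[{\rm (iii)}] $\FF[x,v]$ and $\FF[y,v]$ both have height less than $e(\LL)$.
\end{itemize}
\end{prop}

\begin{proof}
Choose a frame satisfying (i). Replacing $x,v$ by $x-P(u)$, $v+P'(u)y$ for a suitable polynomial $P$, we may assume $|x|\notin\ZZ|u|$. Lemma \ref{L:small} applies, because $e(\LL)>|u|$.

The pivots $u$ and $z$ are different by Lemma \ref{L:nbrs}\,(a). As $|z|\leq|u|$, this means $z\notin\FF[u]$. Lemma \ref{L:small}\,(a) now gives $|x|\leq|z|\leq|u|$. So $|x|<|u|$, the frame is descending, and (ii) holds. By Lemma \ref{L:small}\,(b), $z=cu+Q(x)$. If $c=0$, then $Q$ is linear, since $z$ is one of a pair of generators of $\LL$. Thus we may assume that
$$z=x\qquad\text{or}\qquad z=u+Q(x),\ \text{ where }\ n=\degg\,Q\geq1\ \text{ and }\ n|x|\leq|u|.$$

From now on $x$ and $u$ are fixed. We will modify $y$ and $v$ without changing $\MM=\FF[u,y]$. Step 1 applies to every frame obtained in this way.
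\smallskip

\textbf{Step 1:} \emph{There are $G\in\LL$, scalars $a,b\in\FF$, and an integer $N\geq0$ such that}
\begin{equation}\label{eq:key}
\tau+N(x+a)D_x\tau-b\sigma+G=o(0),
\end{equation}
\emph{and $N=0$ unless $\gamma\geq|x|$.}

If $z=x$, then $\MM'=\FF[x,v+H]$ with $H\in\LL$, and $\langle x,v+H\rangle=\tau+H_u=o(0)$. This has the required form.

Otherwise, $\MM'=\FF[z,r]$ with $r=y-Q'v+H$ and $H\in\LL$, by Lemma \ref{L:nbrs}\,(b). We have
$$o(0)=\langle r,z\rangle=D_xr-Q'D_ur=(Q')^2\tau-2Q'\sigma-Q''v+\langle H,z\rangle+\alpha-Q'\varepsilon.$$
Since $|Q|\leq|u|$ and $\delta\leq|x|$,
\begin{equation}\label{eq:Q}
|Q^{(j+1)}|\leq\gamma-j\delta\qquad\text{for all }j\geq0.
\end{equation}
In particular, $\alpha-Q'\varepsilon=o(0)$. With $H_1=\langle H,z\rangle\in\LL$, we obtain
\begin{equation}\label{eq:E}
(Q')^2\tau-2Q'\sigma-Q''v+H_1=o(0).
\end{equation}
When $n=1$, dividing by the scalar $(Q')^2$ gives \eqref{eq:key} with $N=0$.

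Let $n\geq2$, so that $\gamma\geq|x|$. Apply $D_x^N$ to \eqref{eq:E}, where $N=2n-2$, and expand by the Leibniz rule. By \eqref{eq:higher} and \eqref{eq:Q}, a term has negative degree if it contains $D_x^j\sigma$ with $j\geq1$, or $D_x^jv$ or $D_x^j\tau$ with $j\geq2$. The coefficients of $\sigma$, $v$, and $D_xv$ are multiples of $Q^{(N+1)}$ or $Q^{(N+2)}$, and these vanish because $N\geq n$. The polynomial $(Q')^2$ has degree $N$ in $x$, so its $(N-1)$st derivative is $\lambda(x+a)$ for some $\lambda\in\FF^*$ and $a\in\FF$. What remains is
$$\lambda\tau+N\lambda(x+a)D_x\tau+D_x^NH_1=o(0).$$
This is \eqref{eq:key} with $b=0$.
\smallskip

\textbf{Step 2:} \emph{The frame can be chosen so that $D_x\tau=o(-\delta)$, $|y|\neq|u|$, and \eqref{eq:key} holds with $G=0$.}

Apply $D_x$ to \eqref{eq:key}. By \eqref{eq:higher}, both $D_x\sigma$ and $N(x+a)D_x^2\tau$ are $o(-\delta)$. Therefore,
\begin{equation}\label{eq:key2}
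(N+1)D_x\tau+G_x=o(-\delta).
\end{equation}
One more application of $D_x$ shows that the polynomial $G_{xx}$ has negative degree, so $G_x\in\FF[u]$. For $P\in\FF[u]$, replacing $y,v$ by $y+P$, $v+xP'$ adds $P''$ to $D_x\tau$. Taking $P''=G_x/(N+1)$, we achieve $D_x\tau=o(-\delta)$. A further such replacement with $P\in\FF u$ achieves $|y|\neq|u|$ and does not affect $D_x\tau$.

Now apply Step 1 to the new frame. This time \eqref{eq:key2} gives $G_x=0$, so $G=R'(u)$ for some polynomial $R$. Replacing $v$ by $v+R(u)$ adds $G$ to $\tau$, and leaves $y$, $\sigma$, and $D_x\tau$ unchanged. This completes Step 2.
\smallskip

\textbf{Step 3:} \emph{For this frame, {\rm (iii)} holds.}

By \eqref{eq:tau}, $D_u\sigma=o(-\delta)$. By Lemma \ref{L:der}\,(a) and \eqref{eq:higher},
\begin{equation}\label{eq:thetasigma}
\theta\sigma=D_u\sigma\,\theta u+o(|x|-\gamma-\delta).
\end{equation}
Hence $|\theta\sigma|<|u|-\delta$. Either $|\sigma|=|\theta\sigma|$ or $|\sigma|=0$, and $|u|-\delta>0$, so
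\begin{equation}\label{eq:sigmabound}
|\sigma|<|u|-\delta.
\end{equation}
Put $m=\max(|\sigma|,0)$. If $N\neq0$, then $\gamma\geq|x|$, and \eqref{eq:thetasigma} gives $|D_u\sigma|\leq m-|u|$. Together with \eqref{eq:tau}, this shows that $N(x+a)D_x\tau=o(m)$. So in all cases \eqref{eq:key} becomes
\begin{equation}\label{eq:taufinal}
\tau=b\sigma+o(m).
\end{equation}

Suppose $|y|>|u|$. Then $|\sigma|>0$, and $|y|=|u|+|\sigma|<2|u|-\delta$ by \eqref{eq:sigma} and \eqref{eq:sigmabound}. Moreover, $|\tau|\leq|\sigma|$ by \eqref{eq:taufinal}, so $|v|\leq|y|$ by \eqref{eq:euler}. Thus $\MM$ is exceptional, contrary to our assumption.

Hence $|y|<|u|$. Then $|\sigma|<0$ by \eqref{eq:sigma}, and $|\tau|<0$ by \eqref{eq:taufinal}. Therefore $\langle x,v\rangle=\tau$ and $\langle y,v\rangle=\alpha\tau-\sigma(\sigma+\varepsilon)$ have negative degree. By Lemma \ref{L:der}\,(c), this is (iii).
\end{proof}

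\section{Tame Automorphisms of $\PP_2$}\label{S:P2}

Form the graph whose vertices are the polarizations and whose edges join neighbors. Let $\X$ be the complex obtained from this graph by attaching a $2$-cell along
\begin{itemize}
\item every closed path all of whose edges have the same pivot, and
\item the square $\FF[x,u]$, $\FF[x,v]$, $\FF[y,v]$, $\FF[y,u]$ of every frame $(x,y;u,v)$.
\end{itemize}
The Poisson automorphisms of $\PP_2$ act on $\X$. Call a sink a \emph{root} if it is not an exceptional neighbor of any polarization. The theorems of the introduction rest on the following result.

\begin{thm}\label{T:sink}
A connected component of $\X$ contains at most one root. If it contains a root, then it is simply connected.
\end{thm}

\subsection{Proof of Theorem \ref{T:sink}}\hfil

\begin{lemma}\label{L:push}
Let $\MM$ and $\MM'$ be ordinary lower neighbors of $\LL$. Then the path $\MM,\LL,\MM'$ is homotopic in $\X$, with fixed endpoints, to a path whose vertices all have height less than $e(\LL)$.
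\end{lemma}

\begin{proof}
We may assume that $\MM\neq\MM'$ and that their pivots $u,z$ satisfy $|z|\leq|u|$. Take the frame given by Proposition \ref{P:square}, and let $\LL^-=\FF[x,v]$. By Lemma \ref{L:nbrs}\,(a), $\LL^-$ is the unique lower neighbor of $\LL$ whose pivot is a nonconstant element of $\LL$ of least degree. The square of the frame deforms the path $\MM,\LL,\LL^-$ into $\MM,\FF[y,v],\LL^-$. If $\MM'\neq\LL^-$, apply Proposition \ref{P:square} to the pair $\MM',\LL^-$, and deform the path $\LL^-,\LL,\MM'$ in the same way.
\end{proof}

Well-order the polarizations so that the height is nondecreasing. For an initial segment $I$, let $\X_I$ be the graph induced on $I$. Say that a sink in $I$ is \emph{free in $I$} if it is not an exceptional neighbor of a member of $I$. When $I$ consists of all the polarizations, the free sinks are the roots. So it is enough to prove the following statement by transfinite induction.
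\smallskip

\textit{Claim: Each component of $\X_I$ contains at most one sink that is free in $I$. If it contains one, then every closed path in that component is contractible in $\X$.}
\smallskip

Paths are finite, and a sink that is free in $I$ is free in every smaller segment containing it. Hence the claim passes to limits. Assume it holds for $I$, and let $I'=I\cup\{\LL\}$ be the next segment. Note that $I$ contains every polarization of height less than $e(\LL)$.

Suppose $\LL$ has a neighbor $\LL'\in I$ of the same height. By Lemma \ref{L:height}\,(b), the edge from $\LL$ to $\LL'$ is homotopic to a path through a common lower neighbor. Such edges may therefore be disregarded. If $\LL$ is a sink, it forms a new component by itself, and there is nothing to prove.

Assume $\LL$ is not a sink. By Lemma \ref{L:push}, its ordinary lower neighbors, if there are any, lie in a single component $C_0$ of $\X_I$. By Proposition \ref{P:exc}, each exceptional neighbor $\MM$ of $\LL$ is a sink that is free in $I$. By induction, $\MM$ is the only free sink in its component $C_\MM$ of $\X_I$. In particular, the components $C_\MM$ are pairwise distinct, and none of them contains a sink that is free in $I'$.

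The component $C$ of $\LL$ in $\X_{I'}$ is made up of $\LL$, $C_0$, and the $C_\MM$, and the other components are unchanged. Any sink in $C$ that is free in $I'$ must lie in $C_0$, so there is at most one. Suppose there is one. Then $C_0$ is different from every $C_\MM$, and each $C_\MM$ is attached to $\LL$ by a single edge. Closed paths in $C_\MM$ are contractible by induction, so the excursions of a closed path into the $C_\MM$ can be removed. Lemma \ref{L:push} then deforms the path into $C_0$, where it is contractible by induction. This proves the claim and the theorem. \qed

\subsection{Automorphisms that fix $x_1$}\hfil

\begin{lemma}\label{L:x1}
Let $(x_1,y;u,v)$ be a frame. If $\LL=\FF[x_1,u]$ has no lower neighbor with pivot $x_1$, then $\LL$ is a root.
\end{lemma}

\begin{proof}
Suppose $\LL$ has a lower neighbor with some other pivot $z$. Then $z\notin\FF[x_1]$, so $D_uz$ is a nonzero polynomial. By Lemma \ref{L:height}\,(a), $2(e(\LL)-|z|)>|\omega|>2|x_1|$. Lemma \ref{L:der}\,(b) then gives $|D_uz|\leq|z|+|x_1|-e(\LL)<0$, which is impossible. Thus $\LL$ is a sink.

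No nonconstant polynomial has degree less than $|x_1|$. In the setting of Definition \ref{D:exc}, on the other hand, every nonconstant element of the exceptional neighbor has degree greater than $|x|$, by Proposition \ref{P:exc}\,(a). So an exceptional neighbor cannot contain $x_1$.
\end{proof}

The polarization $\LL_0=\FF[x_1,x_2]$ has the least possible height, so it is a root by Lemma \ref{L:x1}. It is fixed by $\ft$ and the transvections, and $\fs$ moves it to a neighbor. Hence $\varphi(\LL_0)$ lies in the component $\X_0$ of $\LL_0$ for every $\varphi\in\TT$. By Theorem \ref{T:sink},
\begin{equation}\label{eq:crit}
\text{if $\varphi$ is tame and $\varphi(\LL_0)$ is a root, then $\varphi(\LL_0)=\LL_0$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:tame}\,{\rm (a)} for $\PP_2$]
Let $\varphi$ be tame with $\varphi(x_1)=x_1$. By Lemma \ref{L:nbrs}\,(a), every neighbor of $\varphi(\LL_0)$ with pivot $x_1$ has the form $\varphi\phi_g\fs(\LL_0)$. Since the heights are well ordered, there is $\psi\in\TT_0$ such that $\varphi\psi(\LL_0)$ has no lower neighbor with pivot $x_1$. By Lemma \ref{L:x1} and \eqref{eq:crit}, $\varphi\psi(\LL_0)=\LL_0$. Lemma \ref{L:stab}\,(a) gives $\varphi\psi\in\TT_0$, so $\varphi\in\TT_0$. The converse is clear.
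\end{proof}

\begin{prop}\label{P:nagata}
Assume $h\in\FF[x_1]\setminus\FF$ and $\degg\,f\geq2$. Then no tame automorphism of $\PP_2$ fixes $x_1$ and sends $x_2$ to $u=x_2+hf'(\Delta_h)$.
\end{prop}

\begin{proof}
Let $(x_1,y;u,v)$ be the frame of $\nu_{h,f}$, and set $\LL=\FF[x_1,u]$. By \eqref{eq:nu}, $hv+u^2=\Delta_h$. The leading monomial of $u$ involves $x_2$ or $y_2$, so $|x_1|$ and $|u|$ are linearly independent. It follows that $e(\LL)=|x_1|+|u|$, and that distinct monomials $x_1^iu^j$ have distinct degrees. For any $G\in\LL$,
$$h\,\langle x_1,v+G\rangle=D_u\Delta_h+(hG_u-2u).$$
By Lemma \ref{L:der}\,(b), $|D_u\Delta_h|\leq|\Delta_h|-|u|<0$. The coefficient of $u$ in $hG_u-2u\in\FF[x_1][u]$ is nonzero, because $h$ is not a unit. So $|hG_u-2u|\geq|u|>|h|$, and $\langle x_1,v+G\rangle$ has positive degree. Thus $\LL$ has no lower neighbor with pivot $x_1$, and it is a root by Lemma \ref{L:x1}. Since $u$ involves $y_2$, we have $\LL\neq\LL_0$. The result follows from \eqref{eq:crit}.
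\end{proof}

\subsection{The presentation of the tame group}\hfil

\begin{proof}[Proof of Theorem \ref{T:tame}\,{\rm (b)} for $\PP_2$]
Let $\Y$ be the bipartite graph whose vertices are the subalgebras $\varphi(\FF[x_1])$ and $\varphi(\LL_0)$ for $\varphi\in\TT$, these two being adjacent for each $\varphi$. Its vertex set is $\TT/\TT_1\sqcup\TT/\TT_2$, and its edge set is $\TT/(\TT_1\cap\TT_2)$. The natural map from $\TT_1*_{\TT_1\cap\TT_2}\TT_2$ to $\TT$ is onto. Its kernel acts freely on the tree of the amalgam with quotient $\Y$, so it is the fundamental group of $\Y$ (see \cite[Ch.~I]{Serre}).

The word $\fs\ft\fs\ft\fs^{-1}\ft\fs^{-1}\ft$ corresponds to the octagon in $\Y$ formed by the four polarizations and the four pivots in the square of $(x_1,y_1;x_2,y_2)$. Its conjugates correspond to the translates of this octagon under $\TT$. Let $\overline\Y$ be obtained from $\Y$ by filling in all these octagons. We must show that $\overline\Y$ is simply connected.

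By Lemma \ref{L:stab}\,(b), every frame $(x,y;u,v)$ with $\FF[x,u]$ in the orbit $\TT\LL_0$ comes from a tame automorphism. So this orbit is the vertex set of $\X_0$. Send an edge of $\X_0$ with pivot $x$ to the path of length $2$ through the vertex $\FF[x]$. Closed paths with a common pivot go into the star of a vertex, and squares go to octagons. We thus obtain a map $\X_0\to\overline\Y$.

By part (a), the vertices of $\Y$ adjacent to $\FF[x_1]$ are the $\psi(\LL_0)$ with $\psi\in\TT_0$. Any two of them are joined in $\X_0$ by a path with constant pivot $x_1$. By translation, the same holds at each vertex $\varphi(\FF[x_1])$. Hence our map is surjective on fundamental groups. As $\X_0$ is simply connected by Theorem \ref{T:sink}, so is $\overline\Y$.
\end{proof}

\section{Tame Automorphisms of $\A_2$}\label{S:A2}

In this section, we transfer the results to the Weyl algebra and complete the proofs of the main theorems. Lemma \ref{L:transfer} is essentially due to Belov-Kanel and Kontsevich \cite{BKK}. We include the short proof, since we need the identity on which it is based.

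\subsection{Restriction to the center modulo $p$}\hfil\smallskip

A word $w$ in transvections and elements of $\Sp_4(\FF)$ defines automorphisms $w_\A$ of $\A_2$ and $w_\PP$ of $\PP_2$. Choose a finitely generated subring $R\subseteq\FF$ over which the letters of $w$ are defined. Enlarge it so that every residue field $R/\mathfrak m$ has characteristic $p$ greater than $3$ and greater than the total degrees of the polynomials involved. The maximal ideals $\mathfrak m$ of $R$ have intersection $0$.

Over $R/\mathfrak m$, the elements $z_i^p$ are central in the Weyl algebra. Let $\Fr$ be the injective ring homomorphism from the polynomial algebra to the Weyl algebra that raises the scalars and the generators $z_i$ to the $p$th power. We use the following case of Jacobson's formula \cite[Ch.~V, Sec.~7]{Jac}: if the elements $\ad_a^j(b)$ for $j\geq0$ commute with each other, then
\begin{equation}\label{eq:jac}
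(a+b)^p=a^p+b^p+\ad_a^{p-1}(b).
\end{equation}

\begin{lemma}\label{L:transfer}
Modulo each $\mathfrak m$, we have $w_\A(z_i)^p=\Fr(w_\PP(z_i))$ for $1\leq i\leq4$. Moreover, $w_\A$ fixes $z_i$ if and only if $w_\PP$ does. In particular, $w_\A\mapsto w_\PP$ is an isomorphism between the two tame groups.
\end{lemma}

\begin{proof}
When $w$ is a single letter, the identity follows from \eqref{eq:jac}, whose last term vanishes by the choice of $p$. It says that $w_\A\circ\Fr=\Fr\circ w_\PP$, and this relation is preserved under products.

If $w_\A(z_i)=z_i$, then $w_\PP(z_i)=z_i$ modulo every $\mathfrak m$, and hence over $R$. Conversely, if $w_\PP(z_i)=z_i$, then $w_\A(z_i)^p=z_i^p$ modulo $\mathfrak m$. The associated graded algebra for the filtration by total degree is a commutative domain, so $w_\A(z_i)=z_i+c$ modulo $\mathfrak m$ for a scalar $c$. Then $c^p=0$, so $c=0$. As $\mathfrak m$ is arbitrary, $w_\A(z_i)=z_i$.
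\end{proof}

\subsection{Proofs of Theorems \ref{T:wild} and \ref{T:tame}}\hfil\smallskip

The isomorphism of Lemma \ref{L:transfer} matches $\fs$, $\ft$, the transvections, and the stabilizers of $x_1$ in the two tame groups. It matches the groups $\TT_1$, since each is generated by the stabilizer of $x_1$ and the tame maps $x_1\mapsto\lambda x_1+\mu$, $y_1\mapsto\lambda^{-1}y_1$. It matches the groups $\TT_2$ by Lemma \ref{L:stab}. So Theorem \ref{T:tame} for $\A_2$ follows from the case of $\PP_2$.

We turn to Theorem \ref{T:wild}. If $h=0$, then $\nu_{h,f}$ is a transvection. If $h\in\FF^*$, then $\Delta_h=\phi_g\fs(hx_2)$ with $g=x_2^3/(3h)$, so $\nu_{h,f}$ is conjugate in $\TT$ to a transvection.

Now let $h\notin\FF$. For $\PP_2$, the result is contained in Proposition \ref{P:nagata}. Suppose that the automorphism $\nu_{h,f}$ of $\A_2$ equals $w_\A$ for some word $w$. Choose $R$ as above, counting $h$ and $f$ among the polynomials involved and including their coefficients. By Lemma \ref{L:transfer}, $w_\PP(x_1)=x_1$.

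Modulo $\mathfrak m$, apply \eqref{eq:jac} with $a=hy_2$ and $b=x_2^2$. Since $p>3$, this gives $\Delta_h^p=\Fr(\Delta_h)$. Next take $a=x_2$ and $b=hf'(\Delta_h)$. The elements $\ad_a^j(b)=(-1)^jh^{j+1}f^{(j+1)}(\Delta_h)$ commute, and the one with $j=p-1$ is $0$. By \eqref{eq:nu},
$$\Fr(w_\PP(x_2))=w_\A(x_2)^p=x_2^p+h^pf'(\Delta_h)^p=\Fr\big(x_2+hf'(\Delta_h)\big).$$
This holds for every $\mathfrak m$, so $w_\PP(x_2)=x_2+hf'(\Delta_h)$. That contradicts Proposition \ref{P:nagata}. Hence $\nu_{h,f}$ is a wild automorphism of $\A_2$. \qed

\subsection{Special cases}\hfil

\begin{exam}\label{E:nagata}
Take $h=x_1$ and $f=t^2/2$. Write $\Delta=x_1y_2+x_2^2$ and $S(a)=\frac12(\Delta a+a\Delta)$. Then $\ad_{f(\Delta)}=S\circ\ad_\Delta$, and we obtain the wild automorphism $\nu$ of $\A_2$ given by
\begin{align*}
\nu(x_1)&=x_1, & \nu(y_1)&=y_1-S(y_2)+S^2(x_2)+\tfrac13x_1\Delta^3,\\
\nu(x_2)&=x_2+x_1\Delta, & \nu(y_2)&=y_2-2S(x_2)-x_1\Delta^2.
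\end{align*}
In $\PP_2$, where $S$ is multiplication by $\Delta$, the restriction of $\nu$ to $\FF[x_1,x_2,y_2]$ is Nagata's automorphism.
\end{exam}

Since $\nu_{h,f}^m=\nu_{h,mf}$, all the nontrivial powers of $\nu$ are wild. This has the following consequence.

\begin{cor}
The tame automorphisms form a subgroup of infinite index in the automorphism group of $\A_2$, and likewise for $\PP_2$.
\end{cor}

\begin{remark}\label{R:stable}
A version of Smith's argument \cite{Smith} shows that $\nu$ becomes tame in $\A_3$. The map $\exp(\ad_{x_3\Delta})$ agrees with the tame map $\exp(\ad_{x_1x_3y_2})$ on $x_1,x_2,x_3$. So the two differ by a transvection, and $\exp(\ad_{x_3\Delta})$ is tame. Hence so is its linear conjugate $\exp(\ad_{y_3\Delta})$. Conjugating $\exp(\ad_{y_3^2/2})$ by $\exp(\ad_{x_3\Delta})$ gives the tame automorphism
$$\exp\big(\ad_{(y_3-\Delta)^2/2}\big)=\exp\big(\ad_{y_3^2/2}\big)\,\exp\big(-\ad_{y_3\Delta}\big)\,\nu .$$
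Thus Example \ref{E:nagata} does not decide whether $\A_n$ has wild automorphisms for $n\geq3$.
\end{remark}

\end{document}
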